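\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\tY}{\widetilde Y}
\newcommand{\bN}{\bar N}
\newcommand{\half}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Replica symmetry breaking for zeta in a short interval]{One-step replica symmetry breaking for the Riemann zeta function in a short interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arguin and Tai showed that a random model of the Riemann zeta function has the two-overlap distribution of a spin glass with one-step replica symmetry breaking, and conjectured the same for zeta. We prove two unconditional results for zeta itself, at every inverse temperature $\beta>2$, on a typical unit interval at height $T$. On the critical line, the Gibbs measure is carried by boundedly many clusters of width $O(1/\log T)$ at macroscopic distances from each other, and every limit of the two-overlap distribution has exactly two atoms, at $0$ and $1$. At any distance $\eta\to0$ from the line with $\eta\log T\to\infty$, however slowly, the atoms have the conjectured weights $2/\beta$ and $1-2/\beta$, and the statistics are Poisson--Dirichlet. The value of the weights on the line itself is not determined.
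\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
Let $\tau$ be uniform on $[T,2T]$. Fyodorov, Hiary \& Keating \cite{FHK,FK} predicted that the large values of $\log|\zeta(\half+\ii\tau+\ii h)|$, $h\in[0,1]$, behave like those of a log-correlated field. The maximum should be $\log\log T-\frac34\log\log\log T+O(1)$, and the moments $\int_0^1|\zeta|^\beta\,\rd h$ should freeze at $\beta=2$. The leading order of the maximum was obtained in \cite{Naj,ABBRS}, and freezing in \cite{AOR}. After work of Harper \cite{Har19}, Arguin, Bourgade \& Radziwi\l\l{} \cite{ABR1,ABR2} proved that the recentered maximum is tight. Sharp upper bounds for the moments are in \cite{AB}.

These results give the size of the large values, but not their relative position. In branching Brownian motion, two extremal particles separate either very early or very late \cite{ABK}. In spin glass terms, their overlap is $0$ or $1$, which is the signature of one-step replica symmetry breaking (1-RSB). Arguin \& Tai \cite{AT} considered the model $\sum_{p\le T}\Re(U_pp^{-1/2-\ii h})$, with independent uniform phases $U_p$. They proved that for $\beta>2$ its two-overlap distribution tends to
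\begin{equation}\label{eq:conj}
\tfrac2\beta\,\delta_0+\big(1-\tfrac2\beta\big)\delta_1 .
\end{equation}
They conjectured the same limit for zeta, and with it that the large values of zeta lie at distances of order $1$ or $O(1/\log T)$. Ouimet \cite{O18} obtained Poisson--Dirichlet statistics for the model; see also \cite{O26a}.

The closest earlier result for zeta is also due to Ouimet \cite{O26b}. It gives the analogue of \eqref{eq:conj}, and Poisson--Dirichlet statistics, on \emph{expanding} intervals of length $(\log T)^\theta$, $\theta>0$. It applies on lines $\Re s=\half+\eta$ with $\eta\log T$ between $(\log\log T)^{9/2+\e}$ and a power of $\log\log T$. The case of bounded intervals is left there as a conjecture. In this paper we treat bounded intervals, both on the critical line and for all $\eta\to0$ with $\eta\log T\to\infty$.

\subsection{The setting and main results}
Fix $\beta>2$. Let $\sigma=\half+\eta$ with $\eta=\eta(T)$, and put $\psi=\eta\log T$. We consider two regimes, on and off the line:
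\[
\text{(L)}\quad \eta=0,\ \ n=\log\log T;\qquad\qquad
\text{(O)}\quad \eta\to0,\ \ \psi\to\infty,\ \ n=\log(1/\eta).
\]
In both, $e^{-n}$ is the microscopic scale. With $m_n=n-\frac34\log n$, define on $[0,1]$
\begin{equation}\label{eq:mu}
\mu(\rd h)=e^{n-\beta m_n}\,|\zeta(\sigma+\ii\tau+\ii h)|^\beta\,\rd h,\qquad G=\mu/\mu([0,1]).
\end{equation}
Thus $G$ is the Gibbs measure. The overlap is $\rho(h,h')=\min\{1,n^{-1}\log|h-h'|^{-1}\}$. In regime (L) it differs by $o(1)$ from the correlation coefficient used in \cite{AT}. The two-overlap distribution is the law of $\rho$ under $\E G^{\times2}$.

\begin{thm}\label{thm:line}
On the critical line, the following hold for every $\beta>2$.
\begin{enumerate}
\item[(i)] For every interval $I\subseteq[0,1]$ of positive length, $\log\mu(I)$ is tight as $T\to\infty$.
\item[(ii)] For every $\e>0$ there is $K$ such that, for large $T$, with probability at least $1-\e$, there is a union $\mathcal G$ of at most $K$ intervals of length at most $e^{-n}$ with $G(\mathcal G)\ge1-\e$ and
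\[
|h-h'|\notin[Ke^{-n},1/K]\qquad\text{for all }h,h'\in\mathcal G .
\]
\item[(iii)] There is $c=c(\beta)>0$ such that every subsequential weak limit of the two-overlap distribution has the form $x\delta_0+(1-x)\delta_1$ with $c\le x\le1-c$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:off}
Let $\beta>2$, $\eta\to0$ and $\eta\log T\to\infty$. Then {\rm(i)} and {\rm(ii)} hold, and the two-overlap distribution converges weakly to \eqref{eq:conj}. More generally, for every $L$, the array $(\rho(h_k,h_l))_{k,l\le L}$ under $\E G^{\times L}$ converges in law to $(\1_{i_k=i_l})_{k,l\le L}$. Here $i_1,\dots,i_L$ are independent samples from a common set of Poisson--Dirichlet weights of parameter $2/\beta$.
\end{thm}

Theorem \ref{thm:line} proves the clustering conjectured in \cite{AT}, at the conjectured scales. Since $\psi$ may grow arbitrarily slowly in Theorem \ref{thm:off}, a diagonal argument gives the following: for any $\e>0$, if $\psi$ is a large enough \emph{constant}, then all limits of the two-overlap distribution on $\Re s=\half+\psi/\log T$ are within $\e$ of \eqref{eq:conj} in the L\'evy metric.

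We do not prove that $x=2/\beta$ on the critical line, so this part of the conjecture remains open. The weights are sensitive to bounded changes of $\log|\zeta|$. On the line, the factor of $\zeta$ not accounted for by the primes below a small power of $T$ is such a change, and we control only its fourth moment. Convergence in law of the maximum on the line is open as well, see \cite{O26c}.

\subsection{Main Propositions and Proof of the Theorems}
Under the law $\P$ of $\tau$, set $U_p=p^{-\ii\tau}$. Under a second law $\bP$, called \emph{the model}, the $U_p$ are independent and uniform on the unit circle. Put
\[
F(s)=\prod_{p\le T}(1-U_pp^{-s})^{-1}.
\]
In the model, $\mu$ and $G$ are defined by \eqref{eq:mu} with $F(\sigma+\ii h)$ in place of zeta. Write $h\sim h'$ if $|h-h'|\le e^{-n/2}$.

\begin{prop}\label{prop:cluster}
Statements {\rm(i)} and {\rm(ii)} hold for zeta in both regimes, and for the model in regime {\rm(O)}.
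\end{prop}

\begin{prop}\label{prop:transfer}
In regime {\rm(O)}, $\E G^{\times L}[\Phi]-\bE G^{\times L}[\Phi]\to0$ for every continuous $\Phi$ on $[0,1]^L$.
\end{prop}

\begin{prop}\label{prop:gg}
In regime {\rm(O)}, uniformly in measurable $\Phi:[0,1]^L\to[-1,1]$,
\[
\bE G^{\times(L+1)}\big[\Phi\,\1_{h_1\sim h_{L+1}}\big]=\frac1L\,\bE G^{\times L}\Big[\Phi\cdot\Big(\#\{l\le L:h_l\sim h_1\}-\frac2\beta\Big)\Big]+o(1).
\]
\end{prop}

These are proved in Sections 3, 4 and 5, from the estimates of Section 2. The combination of barriers \cite{Bra} with the twisted fourth moment follows the strategy of \cite{ABR1,ABR2}, see also \cite{HRS}. Polynomial approximations whose degree decreases with the scale go back to \cite{Har13,RS}, and we multiply them as in the Brun--Hooley sieve \cite{FH}. Gaussian smoothing is also used in \cite{O26b} to compare arithmetic and independent phases. Here the comparison has a small \emph{relative} error and reaches the primes up to a small fixed power of $T$. Proposition \ref{prop:gg} is a form of the Ghirlanda--Guerra identities, proved by integration by parts as in \cite{AZ,AT,O18}. We claim no novelty for it, and include a short proof that fits our setting.

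\begin{proof}[Proof of Theorem \ref{thm:line}]
Only (iii) remains. By (ii),
\begin{equation}\label{eq:dich}
\lim_{K\to\infty}\limsup_{T\to\infty}\E G^{\times2}\{Ke^{-n}\le|h-h'|\le1/K\}=0,
\end{equation}
so every limit is supported on $\{0,1\}$. By (ii) with $\e=\half$ and Cauchy--Schwarz, $G^{\times2}\{|h-h'|\le e^{-n}\}\ge1/(4K)$ with probability at least $\half$. This bounds $1-x$ from below. By (i), $G([0,\frac13])\,G([\frac23,1])$ exceeds a positive constant with probability at least $\half$. This bounds $x$ from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:off}]
By Proposition \ref{prop:cluster}, \eqref{eq:dich} holds for zeta and for the model. So, with probability tending to one, $\sim$ is an equivalence relation on $h_1,\dots,h_L$, and $\rho(h_k,h_l)=\1_{h_k\sim h_l}+o(1)$.

Apply Proposition \ref{prop:gg} to the indicator of a given partition of the first $L$ samples; by symmetry $h_1$ can be replaced by any of them. In the limit, the next sample joins a given block of size $b$ with probability $(b-2/\beta)/L$. This is the Chinese restaurant process, whose law is that of sampling from Poisson--Dirichlet weights of parameter $2/\beta$ \cite[Theorem 3.2]{Pit}. The case $L=1$ gives \eqref{eq:conj}. This proves the result for the model.

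By \eqref{eq:dich}, we may replace $\1_{h\sim h'}$ by a fixed continuous function of $|h-h'|$, equal to $1$ on $[0,1/2K]$ and to $0$ on $[1/K,1]$, with an error that vanishes as $K\to\infty$. Proposition \ref{prop:transfer} then transfers the result to zeta.
\end{proof}

\section{Estimates on zeta and on its model}

Throughout, $r$ is a large integer, $T$ is large in terms of all other parameters, and $o(1)$ refers to $T\to\infty$. Constants $c,C$ and implied constants may depend on $\beta$ and on the exponents $q,\gamma$ below. They do not depend on $r$ unless written $c_r,C_r$.

\subsection{Mean values}
Extend $U_p$ completely multiplicatively. A polynomial $W=\sum c(k,l)U_k\overline{U_l}$, summed over coprime $k,l\le X$, has \emph{length} $X$. It is \emph{short} if $X\le T^{1/100}$. We write $W\ge0$ if it is non-negative for all values of the phases. In that case $|c(k,l)|\le\bE W$.

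\begin{lem}\label{lem:mean}
If $W\ge0$ is short, then $\E W=(1+O(T^{-1/2}))\bE W$, and for $h\in[0,1]$,
\[
\E\big[|\zeta(\half+\ii\tau+\ii h)|^4W\big]\ll\sup_{|z|\le81/\log T}\bE\big[|F(\half+\ii h+z)|^4W\big]+T^{-1/5}\bE W .
\]
\end{lem}

\begin{proof}
The first claim follows from $\E[U_k\overline{U_l}]\ll T^{-99/100}$ for $k\ne l$. For the second, rotate the phases by $p^{\ii h}$. It then suffices to bound $T^{-1}\int|\zeta(\half+\ii t)|^4W\,w(t/T)\,\rd t$ by the right side at $h=0$. Here $U_p=p^{-\ii t}$, and $w\ge\1_{[1,3]}$ is smooth and supported in $[\half,4]$.

For shifts $z_1,\dots,z_4\ll1/\log T$, let $A_z=\zeta(2+\sum z_i)^{-1}\prod_{i\le2<j}\zeta(1+z_i+z_j)$, and let $A^T_z$ be its Euler product over $p\le T$. Put
\[
\mathcal D_z(k,l)=\frac{A_z}{A_z^T}\,\bE\Big[U_k\overline{U_l}\,F(\half+z_1)F(\half+z_2)\overline{F(\half+\bar z_3)F(\half+\bar z_4)}\Big].
\]
Comparing local factors shows that this is the quantity $(kl)^{-1/2}Z_{z_1,z_2,z_3,z_4,k,l}(0)$ of Hughes \& Young. Their theorem \cite[Theorem 1.1]{HY} states that, for coprime $k,l\le T^{1/100}$,
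\begin{multline*}
\int\Big(\frac kl\Big)^{-\ii t}\prod_{i\le2}\zeta(\half+z_i+\ii t)\prod_{j>2}\zeta(\half+z_j-\ii t)\,w(t/T)\,\rd t\\
=\sum_{z'}\mathcal D_{z'}(k,l)\int\Big(\frac t{2\pi}\Big)^{\sum(z_i'-z_i)/2}w(t/T)\,\rd t+O\big(T^{3/4+\e}(kl)^{7/8}\big).
\end{multline*}
The six vectors $z'$ are $z$, $(-z_3,-z_4,-z_1,-z_2)$, and the four obtained by replacing one pair $(z_i,z_j)$, $i\le2<j$, with $(-z_j,-z_i)$.

Multiply by $c(k,l)/T$ and sum. The errors total $O(T^{-1/5}\bE W)$. The left side is holomorphic in $z$, so it suffices to bound it when $|z_i|=3^i/\log T$. There $A_{z'}\ll\log^4T$, while $|A^T_{z'}|\asymp\log^4T$ by Mertens' estimates. H\"older's inequality with the weight $W$ concludes.
\end{proof}

In regime (O), zeta is close to a short polynomial. Let $\chi$ be the density of $1+\sum_{i\ge1}\xi_i/(2i^2)$, with $\xi_i$ independent and uniform on $[0,1]$. For $\Re z\ge0$ its Laplace transform satisfies
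\[
|\tilde\chi(z)|\le e^{-\Re z}\prod_i\min(1,4i^2/|z|)\ll e^{-\Re z-c\sqrt{|z|}}.
\]
The smooth function $\varphi(x)=\int_x^\infty\chi$ equals $1$ for $x\le1$ and $0$ for $x\ge2$. Set
\[
X=T^{1/\sqrt\psi},\qquad D(s)=\sum_kU_kk^{-s}\varphi(\log k/\log X).
\]
Note that $\log X=\sqrt\psi/\eta\ge\sqrt{\log T}$. By Fourier inversion, for $x\ge0$,
\begin{equation}\label{eq:kernel}
e^{-\eta x}\Big(1-\varphi\Big(\frac x{\log X}\Big)\Big)=\int\mathcal K(y)e^{\ii xy}\rd y,\qquad
\mathcal K(y)=\frac{\tilde\chi((\eta+\ii y)\log X)}{2\pi(\eta+\ii y)}\ll\frac{e^{-\sqrt\psi-c\sqrt{|y|\log X}}}{\eta}.
\end{equation}
We treat three cases together. Each has a law and a field $Z$:
\[
\text{(L)}\ \ \P,\ Z(h)=\zeta(\half+\ii\tau+\ii h);\qquad
\text{(O)}\ \ \P,\ Z(h)=D(\sigma+\ii h);\qquad
\text{(M)}\ \ \bP,\ Z(h)=F(\sigma+\ii h).
\]
Case (M) uses the parameters of regime (O). In statements about all three cases, $\P$ and $\E$ refer to the relevant law.

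\subsection{The tree}
Let $N=\lfloor n\rfloor-r$. For $r\le j\le N$ put
\[
\ell_j=\min(j,n-j)\ge r,\qquad\lambda_j=e^j .
\]
The \emph{levels} are the integers $r<j\le\bN$. In regime (L), $\bN=N$ and we put $a=1$. In regime (O), $\bN=N+1$ and we put
\[
\ell_{N+1}=r^2,\qquad\lambda_{N+1}=e^{n+r},\qquad a=\exp(-r^{3/2}).
\]
Level $j$ carries the primes $\mathcal P_j=\{p:e^{j-1}<\log p\le\lambda_j\}$ and the precision $\delta_j=a\ell_j^{-3}$. Let $F_j$ be the part of the product $F$ over $\mathcal P_j$. The smallest primes are collected in $M(s)=\prod_{\log p\le e^r}(1-U_pp^{-s})$.

The \emph{vertices} of level $j$ are the dyadic subintervals of $[0,1)$ with length in $(\delta_j/2\lambda_j,\delta_j/\lambda_j]$. These partitions are nested. We identify a vertex with its left endpoint, and write $v_j(h)$ for the vertex of level $j$ containing $h$. The \emph{leaves} are the vertices of level $\bN$. Their length is between $c_re^{-n}$ and $C_re^{-n}$. For $v$ of level $j$, put
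\[
Y_v=\Re\sum_{p\in\mathcal P_j}U_pp^{-\sigma-\ii v},\qquad\tY_v=Y_v+\delta_j\xi_v,
\]
where the $\xi_v$ are auxiliary independent standard Gaussians. Let $s_j$ be the variance of $\tY_v$ in the model. There $\bE e^{zY_v}\le e^{z^2s_j/2}$ for real $z$. The Prime Number Theorem gives, for $0\le d\le1$,
\begin{equation}\label{eq:pnt}
\sum_{p\in\mathcal P_j}\frac{\cos(d\log p)}{p^{2\sigma}}=\int_{e^{j-1}}^{\lambda_j}e^{-2\eta x}\cos(dx)\frac{\rd x}x+O(e^{-j}),
\end{equation}
which is $O(e^{-j}/d)$ if $d>0$. In particular $s_j=\half+O(\ell_j^{-6})$ for $j\le N$, and $s_{N+1}=r/2+O(1)$. With $\alpha=m_n/n$, define
\[
V_k(h)=\sum_{r<j\le k}\tY_{v_j(h)},\qquad t_k=\sum_{r<j\le k}s_j,\qquad B_k(h)=V_k(h)-2\alpha t_k .
\]
For $k\le N$ we have $t_k=(k-r)/2+O(1)$, so $V_k=B_k+m_n+O(r+n-k)$. Finally, let $\bP^*$ be the law under which the $\tY_v$ are independent centered Gaussians of variance $s_j$. It describes a branching random walk.

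\subsection{Comparison of densities}
Let $\mathcal V$ be a set of vertices with at most $m$ on each level. Here $m\le2$ in regime (L), and $m$ is any fixed integer in regime (O). Let $|u_v|\le m\ell_j$ for $v\in\mathcal V$ of level $j$. Write $\phi_s$ for the centered Gaussian density of variance $s$. The density of $(\tY_v)_{v\in\mathcal V}$ at $u$ is $\E\prod_jf_j$, where $j$ runs over the levels that meet $\mathcal V$ and
\[
f_j=\prod_{v\in\mathcal V\text{ of level }j}\phi_{\delta_j^2}(u_v-Y_v).
\]
Put $H_j=\lceil(\log T/\lambda_j)^{1/2}\rceil$. Our choice of parameters ensures that
\begin{equation}\label{eq:budget}
m^3\ell_j/\delta_j\le H_j^{1/16},\qquad\sum_j2H_j\lambda_j\le\tfrac1{200}\log T .
\end{equation}

\begin{lem}\label{lem:sieve}
{\rm(a)} There are polynomials $f_j^+,E_j\ge0$ in the phases of $\mathcal P_j$, of length $\exp(2H_j\lambda_j)$, with
\[
f_j\le f_j^+\le f_j+2E_j,\qquad(\bE E_j^2)^{1/2}\le\exp(-H_j^{1/3})\,\bE f_j .
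\]
{\rm(b)} Let $Q\ge0$ have length $T^{1/200}$ and involve no prime from a level that meets $\mathcal V$. Then
\[
\E\Big[Q\prod_jf_j\Big]=(1+\theta)\,\bE Q\prod_j\bE f_j,
\]
where $\theta=O(e^{-r})$ in regime {\rm(L)} and $\theta=o(1)$ in regime {\rm(O)}, uniformly in $\mathcal V,u,Q$.
\end{lem}

\begin{proof}
Drop the index $j$, and let $Y\in\mathbb R^d$, $d\le m$, be the vector of the $Y_v$ on this level. We have
\begin{equation}\label{eq:fourier}
f=(2\pi)^{-d}\int_{\mathbb R^d}e^{-\delta^2|\xi|^2/2}e^{\ii\xi\cdot u}e^{-\ii\xi\cdot Y}\rd\xi .
\end{equation}
Restrict to $|\xi|\le H^{1/4}$ and replace $e^{-\ii\xi\cdot Y}$ by its Taylor polynomial of degree $2H-1$. This gives a real polynomial $P$ with
\[
|f-P|\le E:=\delta^{-d}\Big(e^{-\delta^2\sqrt H/4}+\frac{(H^{1/4}|Y|)^{2H}}{(2H)!}\Big).
\]
Take $f^+=P+E$. The $L^{4H}(\bP)$ norm of $|Y|$ is $O(\sqrt{mHs_j})$, and $s_j\le\ell_j$. So \eqref{eq:budget} gives $(\bE E^2)^{1/2}\le\exp(-2H^{1/3})$. On the other hand, $|Y|^2\le2ms_j$ with probability at least $\half$, which gives $\bE f\ge\exp(-H^{1/4})$. This proves (a).

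For (b), telescoping gives
\[
0\le\prod_jf_j^+-\prod_jf_j\le2\sum_jE_j\prod_{i\ne j}f_i^+ .
\]
After multiplication by $Q$, both $\prod f_j^+$ and the right side are short and non-negative. Apply Lemma \ref{lem:mean}, then independence in the model. The relative error is $O(T^{-1/2}+\sum_j\exp(-H_j^{1/3}))$.
\end{proof}

\begin{lem}\label{lem:gauss}
Suppose that $m\le j$ and that $|u_v|\le\ell_j$ for the vertices $v\in\mathcal V$ of level $j$.

{\rm(a)} If $\theta_j:=\ell_j^2\sum_{v\ne v'}e^{-j}/|v-v'|\le1$, then $\bE f_j=e^{O(\theta_j+\delta_j)}\prod_v\phi_{s_j}(u_v)$.

{\rm(b)} If the only vertex is $v=v_j(h)$, then for fixed $q\ge0$ and $\Re s\ge\half-81/\log T$,
\[
\bE\big[|F_j(s)|^qf_j^+\big]=e^{qu_v+O(\ell_j\Delta_j)}\,\bE f_j,\qquad\Delta_j=\delta_j+\min(1,\lambda_j|s-\sigma-\ii h|).
\]
\end{lem}

\begin{proof}
Let $(Y^*(s),(Y^*_v))$ be the centered Gaussian vector with the covariance of $(\Re\sum_{\mathcal P_j}U_pp^{-s},(Y_v))$ in the model. For $|\xi|\le e^{j^2}$, a Taylor expansion prime by prime gives
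\[
\bE\big[|F_j(s)|^qe^{-\ii\xi\cdot Y}\big]=\bE\big[e^{qY^*(s)-\ii\xi\cdot Y^*}\big]\exp\Big(O\Big(j^3e^{3j^2}\sum_{p\in\mathcal P_j}p^{-3/2}\Big)\Big).
\]
For all $\xi$, both expectations are at most $e^{Cs_j}$ in modulus. Insert this in \eqref{eq:fourier}, using $\delta_j\ge\exp(-2j^{3/2})$ and $p>\exp(e^{j-1})$. We find that $\bE[|F_j(s)|^qf_j]$ equals its Gaussian analogue up to $O(\exp(-e^{j/2}))$. The Gaussian expressions below are at least $e^{-Cj^3}$, so this is a relative error $O(\delta_j)$.

In (a), the Gaussian analogue is the density with covariance $s_j\mathrm{Id}+\Sigma$, where $\sum|\Sigma_{vv'}|\ll\theta_j/\ell_j^2$ by \eqref{eq:pnt}. Expanding the inverse and the determinant gives the claim.

In (b), let $c'$ be the covariance of $Y^*(s)$ and $Y_v^*$, and $s'$ the variance of $Y^*(s)$. Both are $s_j(1+O(\Delta_j))$, since $\lambda_j|h-v|\le\delta_j$. The Gaussian analogue is
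\[
e^{q^2s'/2}\phi_{s_j}(u_v-qc')=e^{qu_v+O(\ell_j\Delta_j)}\phi_{s_j}(u_v).
\]
Replacing $f_j$ by $f_j^+$ adds at most $2\exp(Cs_j-H_j^{1/3})\bE f_j$, by Cauchy--Schwarz. By \eqref{eq:budget}, this is again a relative error $O(\delta_j)$.
\end{proof}

Call an event \emph{boxed} if it forces $|\tY_v|\le\ell_j$ for each variable on which it depends. For $d>0$, let $k(d)$ be the largest $k\in(r,N]$ with $e^kd<\ell_k^5$, and let $k(d)=r$ if there is none. For $k(|h-h'|)<j\le N$, the vertices $v_j(h)$ and $v_j(h')$ are distinct, and $\theta_j\le4\ell_j^{-3}$ for this pair. Hence Lemmas \ref{lem:sieve}(b) and \ref{lem:gauss}(a) give, in all three cases,
\begin{equation}\label{eq:compare}
\P(E)=(1+O(1/r))\,\bP^*(E)
\end{equation}
for each boxed event $E$ that depends only on the path of $h$ and on the vertices $v_j(h')$ with $k(|h-h'|)<j\le N$. If $k(|h-h'|)=r$, the whole path of $h'$ may be included.

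\begin{lem}\label{lem:cond}
Fix $h$ and $r\le k\le\bN$. Let $\E_u$ be the expectation conditioned on $\tY_{v_j(h)}=u_j$ for $r<j\le k$, where $|u_j|\le\ell_j$. Let $q$ be even, with $q=4$ in case {\rm(L)}.
\begin{enumerate}
\item[(a)] If $k\le N$, then $\E_u|Z(h)|^q\le\exp(qV_k+C(r+n-k))$.
\item[(b)] If $k<\bN$, then $\P_u(|\tY_{v_{k+1}(h)}|>\ell_{k+1})\ll\exp(-c\ell_k^2)$.
\item[(c)] In cases {\rm(O)} and {\rm(M)}, if $k=\bN$, then $\E_u\big(|Z(h)M(\sigma+\ii h)|^2e^{-2V_{\bN}}-1\big)^2\ll a$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\bE_u^+[\,\cdot\,]=\bE[\,\cdot\prod f_j^+]/\prod\bE f_j$. This positive functional dominates $\bE_u$. By Lemmas \ref{lem:mean} and \ref{lem:sieve}, $\E_uQ\ll\bE_u^+Q$ for every $Q\ge0$ of length $T^{1/200}$. Each prime outside the levels $r<j\le k$ contributes a factor $\exp(O(p^{-2\Re s}))$ to $\bE_u^+|F(s)|^q$. So Lemma \ref{lem:gauss}(b) gives
\[
\bE_u^+|F(\sigma+\ii h+z)|^q\le e^{qV_k+C(r+n-k)}\qquad\text{for }|z|\le81/\log T,\ k\le N.
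\]
This proves (a) in case (M). By Lemma \ref{lem:mean} it also proves (a) in case (L), where the term $T^{-1/5}$ is harmless since $|V_k|\le n^2$.

In regime (O) we have $\sum_j\ell_j\delta_j\ll a$ and $\sum_{\log p>\lambda_{\bN}}p^{-2\sigma}\ll a$. So for $k=\bN$,
\[
\bE_u^+|(FM)(\sigma+\ii h)|^q=(1+O(a))e^{qV_{\bN}}.
\]
Taking $q=0,2,4$ gives (c) in case (M), even with $\bE_u^+$ in place of $\bE_u$.

For case (O), take $s=\half+\ii h-\ii y$. Then $\sum_j\ell_j\Delta_j\ll r^2+\log^2(2+|y|/\eta)$, so for every $k$,
\[
\bE_u^+|F(\half+\ii h-\ii y)|^q\le C_r\,(\psi e^{n-k})^C\exp\big(qV_k+C\log^2(2+|y|/\eta)\big).
\]
By \eqref{eq:kernel}, $(F-D)(\sigma+\ii h)=\int F(\half+\ii h-\ii y)\mathcal K(y)\,\rd y$. Minkowski's inequality and $\psi^Ce^{-\sqrt\psi}\to0$ yield
\[
\bE_u^+|(F-D)(\sigma+\ii h)|^q=o(1)\,e^{qV_k+C(n-k)}.
\]
As $|M|\le C_r$, the bounds (a) and (c) hold for $D$ under $\bE^+_u$. They pass to $\E_u$ because $|D|^q$ and $(|DM|^2e^{-2V_{\bN}}-1)^2$ are non-negative polynomials of length $T^{o(1)}$.

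For (b), apply Lemma \ref{lem:sieve}(b) to $Q=Y_{v_{k+1}(h)}^{2J}$ with $J=\lfloor c\ell_{k+1}^2/s_{k+1}\rfloor\le H_{k+1}$. It gives $\E_uQ\ll(CJs_{k+1})^J$. For small $c$, Markov's inequality bounds $\P_u(|Y_{v_{k+1}(h)}|>\ell_{k+1}/2)$ by $O(e^{-J})$, and $J\gg\ell_k^2$. The Gaussian noise obeys the same bound.
\end{proof}

\subsection{Random walk estimates}
Define the barrier $b_j=r^{7/4}+\ell_j^{1/20}$.

\begin{lem}\label{lem:ballot}
Let $r\le k<k'\le N$, $l=k'-k$ and $\kappa_l=n^{3l/2n}l^{-3/2}$. Then $\kappa_l\ll1$, and for all real $x,y$,
\begin{multline*}
\bP^*\big(B_j\le b_j\text{ for }k<j<k',\ B_{k'}\in[x,x+1]\ \big|\ B_k=y\big)\\
\ll\kappa_l\,(b_k+b_{k'}+|x|+|y|)^3\,e^{-l+2\alpha(y-x)-c(x-y)^2/l}.
\end{multline*}
Moreover, $\bP^*(B_j\le1\text{ for all }j\le N,\ B_N\in[-1,0])\gg e^{r-N}$.
\end{lem}

\begin{proof}
The bound on $\kappa_l$ holds since $(\log x)/x$ decreases for $x\ge e$. Let $\mathcal W$ be a standard Brownian motion and $t=t_{k'}-t_k=l/2+O(1)$. By the Cameron--Martin formula, we may replace $B_j-B_k$ by $\mathcal W_{t_j-t_k}$ at the cost of the weight
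\[
\exp(-2\alpha\mathcal W_t-2\alpha^2t)\asymp n^{3l/2n}e^{-l+2\alpha(y-x)}.
\]
The last claim then follows from the reflection principle, which gives $\max_{[0,t]}\mathcal W\le1$ and $\mathcal W_t\in[-1,0]$ with probability $\gg t^{-3/2}$.

For the upper bound, let $A=b_k+b_{k'}+|x|+|y|$. Since $\ell_j$ is $1$-Lipschitz, the event forces $\mathcal W_{t_j-t_k}\le A+\min(j-k,k'-j)^{1/20}$ for $k\le j\le k'$. Given these values, the bridges between consecutive times are independent and their maxima have Gaussian tails. So with conditional probability at least $\half$,
\begin{equation}\label{eq:curve}
\mathcal W_s\le A+C(1+\min(s,t-s))^{1/20}\qquad\text{for all }s\le t.
\end{equation}
The maximum $w$ of $\mathcal W$, its time $s$ and the endpoint $z$ have the joint density \cite[Section 2.8]{KS}
\[
\frac{w(w-z)}{\pi s^{3/2}(t-s)^{3/2}}\exp\Big(-\frac{w^2}{2s}-\frac{(w-z)^2}{2(t-s)}\Big),\qquad w\ge\max(0,z).
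\]
Half of the exponent provides the factor $e^{-z^2/4t}$. Integrate what remains over the $w$ allowed by \eqref{eq:curve} and over $s\le t/2$. The range $s\le1$ gives $O(A^2t^{-3/2})$, as $\int_0^\infty ws^{-3/2}e^{-w^2/4s}\rd s\ll1$. The range $s\ge1$ gives $O(t^{-3/2})\int_1^\infty(A+s^{1/20})^3s^{-3/2}\rd s\ll A^3t^{-3/2}$. The range $s\ge t/2$ is symmetric.
\end{proof}

Let $R\ge4r$ be a second parameter. Consider the following conditions on a point $h$:
\begin{enumerate}
\item[(G1)] $|\tY_{v_j(h)}|\le\ell_j$ for $r<j\le\bN$;
\item[(G2)] $B_j\le b_j$ for $r<j\le N$;
\item[(G3)] $B_N\ge-r^2$;
\item[(G4)] $B_j\le-\ell_j^{1/20}$ for all $j\le N$ with $\ell_j\ge R$, and $B_{\lfloor n/2\rfloor}\ge-n^{2/3}$.
\end{enumerate}
Let $\mathcal A$ be the set of points satisfying (G1)--(G3), and $\mathcal G$ the set of \emph{good} points, which satisfy all four. Both sets are unions of leaves.

\begin{lem}\label{lem:one}
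For $|x|\le r^2+1$, let $E_x$ be the event that {\rm(G2)} holds and $B_N\in[x,x+1]$. Then
\[
\bP^*(E_x),\qquad\bP^*(E_x,\text{ \rm(G4) fails}),\qquad\bP^*(E_x,\text{ \rm(G1) fails})
\]
are at most $Ce^{r-N-2x}$ times $r^6$, $\ r^{14}R^{-3/20}+o(1)$ and $e^{-r}$ respectively.
\end{lem}

\begin{proof}
The first bound is Lemma \ref{lem:ballot}. For the second, split the walk at a level $j$ with $\ell_j\ge R$ and $-\ell_j^{1/20}<B_j\le b_j$. There are $O(r^2\ell_j^{1/20})$ unit intervals for $B_j$, and $\kappa_{j-r}\kappa_{N-j}\ll\ell_j^{-3/2}$. Two applications of Lemma \ref{lem:ballot} give the factor $(r^2\ell_j^{1/20})^7\ell_j^{-3/2}$, whose sum over $j$ is $O(r^{14}R^{-3/20})$. Splitting at $\lfloor n/2\rfloor$, the event $B_{\lfloor n/2\rfloor}<-n^{2/3}$ gives the factor $n^Ce^{-cn^{1/3}}=o(1)$.

If (G1) fails at $j\le N$, split the walk at $j-1$ and $j$. The step from $y$ to $y'$ has density $\ll e^{2\alpha(y-y')-c(y-y')^2}$, with $|y-y'|\ge\ell_j-2$. The shorter of the two other segments has length $O(\ell_j)$, so its Gaussian factor confines $y$ or $y'$ to a range of size $O(\ell_j^2)$. Summing over $y,y'$ gives the factor $\ell_j^Ce^{-c\ell_j^2}$. Level $N+1$ is independent of $E_x$ and fails with probability $O(e^{-cr^3})$.
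\end{proof}

By \eqref{eq:compare} and Lemma \ref{lem:one}, in all three cases,
\begin{equation}\label{eq:first}
\P(h\in\mathcal A)\le C_re^{-n},\quad
\P(h\in\mathcal A\setminus\mathcal G)\le(C_rR^{-3/20}+o(1))e^{-n},\quad
\E\big[e^{2V_{\bN}}\1_{h\in\mathcal A}\big]\le e^{2m_n-n+Cr}.
\end{equation}
In particular, the expected number of good leaves is at most $C_r$.

For pairs, we keep track of the second point only after the two paths have separated. For $x\ge0$, let $\mathcal R_k(h';x,y)$ be the event that $|\tY_{v_j(h')}|\le\ell_j$ for $k<j\le N$ and that, for some integer $y'\le y$,
\[
y'+B_j(h')-B_k(h')\le b_j\quad(k<j\le N),\qquad y'+B_N(h')-B_k(h')\ge-x-1 .
\]
It is boxed and depends only on the levels in $(k,N]$. It holds whenever $h'$ satisfies (G1), (G2), $B_k\le y$ and $B_N\ge-x$. Sum Lemma \ref{lem:ballot} over $y'$ and the endpoint, and use \eqref{eq:compare}. For a boxed event $E$ on the path of $h$, and $k=k(|h-h'|)$, we get
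\begin{equation}\label{eq:pair}
\P\big(E\cap\mathcal R_k(h';x,y)\big)\ll\bP^*(E)\,(\ell_k+x+|y|)^6\,e^{k-N+2\alpha(x+y)}.
\end{equation}

Let $\Pi(K)$ be the number of pairs of leaves $(v,v')$ with $Ke^{-n}\le|v-v'|\le1/K$ such that $v$ is good and $\mathcal R_k(v';r^2,-\ell_k^{1/20})$ holds, where $k=k(|v-v'|)$. For large $K$, these distances force $\ell_k\ge\half\log K$. So once $\half\log K\ge R$, \emph{every pair of good leaves at such a distance is counted by} $\Pi(K)$. Given $v$, at most $C_r\ell_k^5e^{n-k}$ leaves $v'$ correspond to a given $k$. Thus \eqref{eq:pair} gives
\begin{equation}\label{eq:Pi}
\E\,\Pi(K)\le\epsilon_r(K):=C_r\sum_{\ell\ge\frac12\log K-1}\ell^{11}e^{-\ell^{1/20}},\qquad\lim_{K\to\infty}\epsilon_r(K)=0 .
\end{equation}

\section{Proof of Proposition \ref{prop:cluster}}

Put $\mu_\gamma(\rd h)=e^{n-\gamma m_n}|Z(h)|^\gamma\rd h$. Call a random variable \emph{negligible} if it tends to $0$ in probability when $T\to\infty$, then $R\to\infty$, then $r\to\infty$. We first show that the mass sits on the good points.

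\begin{lem}\label{lem:upper}
Let $\gamma>2$, with $\gamma<4$ in case {\rm(L)}. Then $\mu_\gamma([0,1])$ is tight and $\mu_\gamma(\mathcal G^c)$ is negligible.
\end{lem}

\begin{proof}
Let $\Omega$ be the event that both of the following hold:
\begin{itemize}
\item $|\tY_v|\le\ell_j$ for every vertex of level $j\le n/2$;
\item there are no $h$ and $k\le N$ with $B_k(h)>b_k$ and $|\tY_{v_j(h)}|\le\ell_j$ for all $j\le k$.
\end{itemize}
Level $j\le N$ has at most $2e^j\ell_j^3/a$ vertices. The moment argument in Lemma \ref{lem:cond}(b), without conditioning, gives $\P(|\tY_v|>\ell_j)\ll e^{-c\ell_j^2}$. For the second condition, take the first such $k$ and use \eqref{eq:compare} and Lemma \ref{lem:ballot}. A union bound gives
\[
\P(\Omega^c)\ll a^{-1}\sum_{j>r}j^3e^{j-cj^2}+a^{-1}\sum_k\ell_k^3e^{r-b_k}\ll e^{-r}.
\]

On $\Omega$, a point outside $\mathcal A$ is of one of two types. For the first type, (G1) fails for the first time at a level $k+1>n/2$, and $B_j\le b_j$ for $j\le k$. Condition on the path up to level $k$ and apply H\"older's inequality with an even $q>\gamma$. By Lemma \ref{lem:cond}(a) and (b), the conditional expectation of $|Z(h)|^\gamma$ on the failure event is at most
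\[
\exp(\gamma m_n+\gamma B_k+C\ell_k-c\ell_k^2).
\]
Since $\gamma>2\ge2\alpha$, Lemma \ref{lem:ballot} and \eqref{eq:compare} show that the expectation of $e^{\gamma B_k}$ over these paths is at most $\exp(-n+C\ell_k+\gamma b_k)$. As $b_k\le2\ell_k^{7/4}$, the expected $\mu_\gamma$-mass of these points is at most
\[
\sum_k\exp(C\ell_k^{7/4}-c\ell_k^2)\le e^{-r}.
\]
For the second type, (G1) and (G2) hold and $B_N<-r^2$. By Lemma \ref{lem:cond}(a) with $k=N$ and Lemma \ref{lem:ballot}, the expected mass of these points is at most
\[
e^{Cr}\sum_{x\le-r^2}|x|^3e^{(\gamma-2)x}\le e^{-r}.
\]
Finally, on the paths that satisfy (G1)--(G3), Lemma \ref{lem:cond}(a) gives $\E_u|Z(h)|^\gamma\le C_re^{\gamma m_n}$; here we condition up to level $N$ only, which suffices for \eqref{eq:first}. Hence $\E\mu_\gamma(\mathcal A)\le C_r$ and $\E\mu_\gamma(\mathcal A\setminus\mathcal G)\le C_rR^{-3/20}+o(1)$. Both claims follow from Markov's inequality.
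\end{proof}

\begin{lem}\label{lem:lower}
In cases {\rm(O)} and {\rm(M)}, $1/\mu_\beta(I)$ is tight for every interval $I\subseteq[0,1]$ of positive length.
\end{lem}

\begin{proof}
Constants may depend on $I$. Take $R=r^{100}$. Let $\mathcal L$ be the set of good $h\in I$ with $B_j\le1$ for all $j\le N$ and $B_N\ge-1$. By Lemmas \ref{lem:ballot} and \ref{lem:one}, $p^*:=\bP^*(h\in\mathcal L)\gg e^{r-N}$. By \eqref{eq:compare}, the Lebesgue measure $|\mathcal L|$ has mean $(1+O(1/r))p^*|I|$.

In the second moment, the pairs with $k(|h-h'|)=r$ contribute at most $(1+O(1/r))(p^*|I|)^2$, by \eqref{eq:compare}. If $k=k(|h-h'|)>r$, then $|h-h'|<\ell_k^5e^{-k}$. Apply \eqref{eq:pair} with $x=1$, and with $y=1$ if $\ell_k<R$ and $y=-\ell_k^{1/20}$ otherwise. These pairs contribute
\[
\ll p^*e^{-N}R^{12}\ll r^{1200}e^{-r}(p^*)^2 .
\]
By Chebyshev's inequality, $|\mathcal L|\ge p^*|I|/2$ with probability $1-O(1/r)$.

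By Lemma \ref{lem:cond}(c), the subset of $\mathcal L$ where $|ZM|<e^{V_{\bN}}/2$ has expected measure $O(ap^*)$. On the rest of $\mathcal L$ we have $|Z|\ge c_re^{m_n}$. So $\mu_\beta(I)\ge c_r$ with probability $1-O(1/r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
We pass between the cases by convolution. Let $\zeta_T(s)=\sum_{k\le T}U_kk^{-s}$. By \cite[Theorem 4.11]{Tit}, $\zeta(s+\ii\tau)=\zeta_T(s)+O(T^{-1/2})$ for $\half\le\Re s\le1$ and $|\Im s|\le2$. If $\omega(x)=\int\mathcal K(y)e^{\ii xy}\rd y$ for $x\ge0$, then
\begin{equation}\label{eq:conv}
\sum_{k\le T}U_kk^{-1/2-\ii h}\omega(\log k)=\int\zeta_T(\half+\ii h-\ii y)\,\mathcal K(y)\,\rd y .
\end{equation}
The mean value theorem for Dirichlet polynomials gives $\E|\zeta_T(\half+\ii y)|^2\ll\log T$ for all real $y$. Each of the three kernels below is $O_\e((y\log T)^{-2})$ for $|y|\ge\e$. So for fixed $\e$, that range contributes $o(1)$ to \eqref{eq:conv} in probability, uniformly in $h\in[0,1]$. Also, a bounded shift of $\tau$ changes its law by $O(1/T)$ in total variation, so Lemma \ref{lem:upper} gives tightness on $[-1,2]$ in case (L).

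\emph{Upper bound on the line.} Take $\omega(x)=\varphi(|x|/\log T)$. Then the left side of \eqref{eq:conv} is $\zeta_T(\half+\ii h)$, and $\|\mathcal K\|_{3/2}\ll(\log T)^{1/3}$. By H\"older's inequality and Lemma \ref{lem:upper} with $\gamma=3$, the variable $e^{-m_n}\max_{[0,1]}|Z|$ is tight. Hence the conclusions of Lemma \ref{lem:upper} extend to all $\gamma>2$ in case (L).

\emph{From $D$ to zeta off the line.} Take the kernel \eqref{eq:kernel}, for which $\|\mathcal K\|_1\ll e^{-\sqrt\psi}$. The left side of \eqref{eq:conv} is $(\zeta_T-D)(\sigma+\ii h)$. By the previous step, the $L^\beta([-1,2])$ norm of $\zeta_T(\half+\ii\,\cdot)$ is at most a tight multiple of
\[
(\log T)^{1-1/\beta}(\log\log T)^{-3/4}\le\psi\,e^{m_n-n/\beta},\qquad n=\log(1/\eta).
\]
Since $\psi e^{-\sqrt\psi}\to0$, Young's inequality and the tightness of $\mu_\beta([0,1])$ give, in regime (O),
\begin{equation}\label{eq:TV}
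\|\mu-\mu_\beta\|_{\rm TV}\to0\quad\text{in probability}.
\end{equation}
In cases (L) and (M), $\mu=\mu_\beta$ by definition.

\emph{Lower bound on the line.} Now let $n=\log\log T$. Choose any $\psi\to\infty$ with $\psi\le n$, put $\eta=\psi/\log T$, and take $\omega(x)=e^{-\eta x}\varphi(|x|/\log X)$. The left side of \eqref{eq:conv} is $D(\half+\eta+\ii h)$. Four integrations by parts give $\mathcal K(y)\ll e^\psi\log T\,(1+|y|\log T)^{-4}$. If $I'$ is the middle third of $I$, then
\[
\|D(\half+\eta+\ii\,\cdot)\|_{L^\beta(I')}\ll e^\psi\|\zeta_T(\half+\ii\,\cdot)\|_{L^\beta(I)}+o(1).
\]
By Lemma \ref{lem:lower}, the left side exceeds $\psi^{-2}e^{m_n-n/\beta}$ with probability tending to one. So on the line, $\P(\mu(I)<e^{-2\beta\psi})\to0$. As $\psi$ may grow arbitrarily slowly, $1/\mu(I)$ is tight.

This proves (i) in all cases, and shows that $G(\mathcal G^c)$ is negligible. For (ii), choose $r$ and then $R$ so that $G(\mathcal G)\ge1-\e$ with probability at least $1-\e/2$. By \eqref{eq:first} and \eqref{eq:Pi}, for large $K$, with probability at least $1-\e/2$ there are at most $K$ good leaves and $\Pi(K)=0$. Leaves have length at most $C_re^{-n}$, so (ii) follows after enlarging $K$.
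\end{proof}

\section{Proof of Proposition \ref{prop:transfer}}

We work in cases (O) and (M). The first step is to replace $\mu$ by a function of the tree. With $\Gamma=\exp(m_n+r^{5/4})$, let
\[
\nu(\rd h)=e^{n-\beta m_n}\min(e^{V_{\bN}(h)},\Gamma)^\beta\,\1_{\mathcal G}(h)\,\rd h .
\]
Each leaf has $\nu$-mass at most $C_r$.

\begin{lem}\label{lem:nu}
The total variation distance between $\mu$ and $|M(\sigma+\ii h)|^{-\beta}\nu(\rd h)$ is negligible.
\end{lem}

\begin{proof}
By \eqref{eq:TV} and Lemma \ref{lem:upper}, we may replace $\mu$ by the restriction of $\mu_\beta$ to $\mathcal G$. In the model, $M$, $1/M$ and their derivatives have second moments at most $e^{Cr}$. By Sobolev's inequality,
\[
\max_h\big(|M|+|M|^{-1}\big)\le e^{Cr}
\]
with probability $1-O(e^{-r})$. This also holds under $\P$, since finitely many phases $p^{-\ii\tau}$ converge in law to independent uniform ones. We work on this event.

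Write $|Z|=|M|^{-1}|ZM|$. Replacing $|ZM|$ by $\min(|ZM|,\Gamma)$ costs at most $e^{Cr-r^{5/4}}\mu_{\beta+1}([0,1])$. This is negligible by Lemma \ref{lem:upper}, because $\mu_{\beta+1}$ does not depend on $r$. Next use
\[
|\min(x,\Gamma)^\beta-\min(y,\Gamma)^\beta|\le\beta\Gamma^{\beta-2}|x^2-y^2|
\]
with $x=|ZM|$ and $y=e^{V_{\bN}}$. By Lemma \ref{lem:cond}(c) and \eqref{eq:first}, the remaining error has expectation at most $\sqrt a\,\exp(Cr+\beta r^{5/4})$, which tends to $0$ as $r\to\infty$.
\end{proof}

Lemma \ref{lem:sieve} compares only boundedly many paths at a time. The next lemma reduces the Laplace transform of $\nu$ to such quantities, using the absence of good pairs at intermediate distances.

\begin{lem}\label{lem:laplace}
Fix $r$ and $R$. Let $g\ge0$ be continuous on $[0,1]$, and let $Q\ge0$ be a fixed polynomial in the phases $U_p$ with $\log p\le e^r$. Then $\E[Qe^{-\nu(g)}]-\bE[Qe^{-\nu(g)}]\to0$.
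\end{lem}

\begin{proof}
Let $K$ and $1/\e$ be large powers of $2$, and let $I_i=[\frac{i-1}K,\frac{i-\e}K)$ for $i\le K$. By \eqref{eq:first}, the probability that there is a good leaf outside these intervals is at most $C_r\e$. For a leaf $v$, let $x_v=1-e^{-\nu(g\1_v)}$. It lies in $[0,1]$, depends only on the path of $v$, and vanishes unless $v$ is good. With all leaves restricted to $I_i$, define
\[
X_i=1-\prod_v(1-x_v)=\sum_vx_v\prod_{w>v}(1-x_w),\qquad A_i=\sum_vx_v\prod_{v<w\le v+Ke^{-n}}(1-x_w).
\]
Let $\mathcal N_i$ be the number of good leaves in $I_i$, and $\Pi_i$ the part of $\Pi(K)$ with both leaves in $I_i$. Then $0\le X_i\le A_i\le\mathcal N_i$ and $A_i-X_i\le\Pi_i$. Telescoping gives
\begin{equation}\label{eq:tele}
\Big|\prod_i(1-X_i)-\prod_i(1-A_i)\Big|\le\sum_i\Pi_i\prod_{l\ne i}(1+\mathcal N_l).
\end{equation}

We bound the right side in the model first. Take an integer $J$, large in terms of $r,K,\e$ and independent of $T$. Let $\mathcal F$ be generated by the $\tY_v$ of levels at most $J$. Let $\bP^J$ be the law under which these levels are as in the model, while the later $\tY_v$ are independent Gaussians of variance $s_j$. Put
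\[
\Lambda_i=\bE^J[\mathcal N_i\mid\mathcal F],\qquad\Lambda'_i=\bE^J[\Pi_i\mid\mathcal F].
\]
These are deterministic functions of the variables of levels at most $J$. The comparison \eqref{eq:compare} also holds for $\bP^J$. So $\bE\sum\Lambda_i\le C_r$ and $\bE\sum\Lambda_i'\le\epsilon_r(K)$, uniformly in $J$ and $\e$.

Under $\bP^J$, different intervals $I_i$ are independent given $\mathcal F$. For $S\subseteq\{1,\dots,K\}$ and $i\notin S$, each term of $\Pi_i\prod_{l\in S}\mathcal N_l$ involves at most $K+1$ vertices on a level $j>J$. They satisfy $\theta_j\le4\ell_j^{-3}+j^2(K+1)^3\e^{-1}e^{-j}$. By Lemma \ref{lem:gauss}(a), for $J$ large,
\begin{equation}\label{eq:factor}
\bE\Big[\prod_{l\in S}\mathcal N_l\,\Big|\,\mathcal F\Big]\le2\prod_{l\in S}\Lambda_l,\qquad
\bE\Big[\Pi_i\prod_{l\in S}\mathcal N_l\,\Big|\,\mathcal F\Big]\le2\Lambda_i'\prod_{l\in S}\Lambda_l .
\end{equation}
Let $\mathcal E\in\mathcal F$ be the event that $\sum\Lambda_i\le\Lambda$ and that all variables of levels at most $J$ are at most $m$ in absolute value. For $m$ large, $\bP(\mathcal E^c)\le C_r/\Lambda+\e$. By \eqref{eq:factor}, the right side of \eqref{eq:tele} has expectation at most $2e^\Lambda\epsilon_r(K)$ on $\mathcal E$.

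We now transfer to $\P$. Let $\Psi\ge0$ be $\1_{\mathcal E}$ times a function supported on a boxed event that involves boundedly many vertices per level. Integrating Lemma \ref{lem:sieve}(b) gives
\[
\E[Q\Psi]=(1+o(1))\,\bE[Q\Psi]\qquad\text{uniformly in }\Psi .
\]
The same holds with $Q=1$. Hence $\P(\mathcal E)=\bP(\mathcal E)+o(1)$, and the bound on \eqref{eq:tele} holds under $\P$ up to a factor $1+o(1)$.

Finally, expand $\prod_i(1-A_i)$ into monomials in the $x_v$. Each involves at most $C_rK^2$ leaves. The sum of their absolute values is at most $\prod_i(1+2^{C_rK}\mathcal N_i)$, whose expectation on $\mathcal E$ is bounded in $T$ by \eqref{eq:factor}. So the two expectations of $Q\1_{\mathcal E}\prod_i(1-A_i)$ differ by $o(1)$. Altogether,
\[
\limsup_{T\to\infty}\big|\E[Qe^{-\nu(g)}]-\bE[Qe^{-\nu(g)}]\big|\le C_r\|Q\|_\infty\big(\e+\Lambda^{-1}+e^\Lambda\epsilon_r(K)\big).
\]
Let $K\to\infty$, then $\Lambda\to\infty$ and $\e\to0$.
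\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
For fixed $r$ and $R$, the pair $((U_p)_{\log p\le e^r},\nu)$ is tight under both laws, with the weak topology on measures. By Lemma \ref{lem:laplace}, along any subsequence on which both laws converge, the limits agree. The measure $|M|^{-\beta}\nu$ is a continuous function of this pair and of $\sigma$. By Lemma \ref{lem:nu}, the two laws of $\mu$ are therefore asymptotically equal. Since $\log\mu([0,1])$ is tight, the same holds for $G$.
\end{proof}

\section{Proof of Proposition \ref{prop:gg}}

We work in the model, and write $\langle\cdot\rangle$ for the average over independent samples $h_1,h_2,\dots$ from $G$. Given $\e>0$, fix $r$ and $R$ with $\limsup_T\bE G(\mathcal G^c)\le\e$. Let
\[
S(h)=\sum_{r<j\le n/2}Y_{v_j(h)} .
\]
On $\mathcal G$ we have $V_{\lfloor n/2\rfloor}=n/2+o(n)$, by (G2) and (G4). The difference $V_{\lfloor n/2\rfloor}-S$ has bounded variance and is independent of $G$. Moreover, $\max_h|S(h)|$ is a maximum of at most $e^n$ sub-Gaussian variables with variance parameter at most $n$, so its second moment is $O(n^2)$. By Cauchy--Schwarz,
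\begin{equation}\label{eq:conc}
\bE\langle S(h_1)\Phi\rangle=\tfrac n2\,\bE\langle\Phi\rangle+O(\sqrt\e\,n).
\end{equation}

We compute the same quantity by integrating by parts in each angle $\vartheta=\arg U_p$. We have $\Re(U_pz)=\partial_\vartheta\Im(U_pz)$ and
\[
\partial_\vartheta\log|F(\sigma+\ii h)|=-\Im(U_pp^{-\sigma-\ii h})+O(1/p).
\]
Since $\sum p^{-3/2}<\infty$, this gives
\begin{equation}\label{eq:ibp}
\bE\langle S(h_1)\Phi\rangle=\beta\,\bE\Big\langle\Phi\Big(\sum_{l\le L}\mathcal C(h_1,h_l)-L\,\mathcal C(h_1,h_{L+1})\Big)\Big\rangle+O(L),
\end{equation}
where
\begin{align*}
\mathcal C(h,h')&=\sum_{r<j\le n/2}\sum_{p\in\mathcal P_j}\Im(U_pp^{-\sigma-\ii v_j(h)})\,\Im(U_pp^{-\sigma-\ii h'})\\
&=\frac12\sum_{r<j\le n/2}\sum_{p\in\mathcal P_j}p^{-2\sigma}\Big(\cos\big((v_j(h)-h')\log p\big)-\Re\big(U_p^2p^{-\ii(v_j(h)+h')}\big)\Big).
\end{align*}
By Sobolev's inequality on each level, the supremum over $h,h'$ of the terms with $U_p^2$ has expectation
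\[
\ll\sum_j\Big(\sum_{p\in\mathcal P_j}p^{-2}\log^2p\Big)^{1/2}\ll1 .
\]
By \eqref{eq:pnt}, the cosine terms sum to $O(n)$ in general, to $n/4+O(r)$ if $h\sim h'$, and to $O(K)$ if $|h-h'|\ge1/K$. By \eqref{eq:dich} for the model, we may therefore replace $\mathcal C(h,h')$ by $\frac n4\1_{h\sim h'}$ in \eqref{eq:ibp}, with an error $o(n)$. Comparing with \eqref{eq:conc} yields
\[
\frac2\beta\,\bE\langle\Phi\rangle=\bE\Big\langle\Phi\Big(\#\{l\le L:h_l\sim h_1\}-L\,\1_{h_1\sim h_{L+1}}\Big)\Big\rangle+O(\sqrt\e)+o(1).
\]
Since $\e$ is arbitrary, the proposition follows. \qed

\end{document}
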